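# Smooth self-similar Navier–Stokes flows from arbitrary scale-invariant data, including large data in $BMO^{-1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bradshaw and Tsai constructed self-similar and discretely self-similar Navier–Stokes flows on $\mathbb R^3$ for large data in $\dot B^{3/p-1}_{p,\infty}$, $3<p<6$, and left large data in $BMO^{-1}$ open. We prove that every divergence-free distribution that is self-similar, discretely self-similar, or a rotated version of either, is the initial value of infinitely many solutions that have the same symmetry and are smooth for $t>0$. For data of any size in $BMO^{-1}$, the solutions are mild, bounded in $BMO^{-1}$, and attain their data weak-$*$. We also determine exactly which scale-invariant data admit a weak solution that is locally square integrable up to $t=0$.

## 1. Introduction

We study
$$\partial_tv-\Delta v+\operatorname{div}(v\otimes v)+\nabla\pi=0,\qquad \operatorname{div}v=0\qquad\text{on }\mathbb R^3\times(0,\infty),\tag{NS}$$
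and its integral form, in which $\mathbb P$ is the Leray projection:
$$v(t)=e^{(t-s)\Delta}v(s)-\int_s^te^{(t-\sigma)\Delta}\mathbb P\operatorname{div}(v\otimes v)(\sigma)\,d\sigma.\tag{1.1}$$

Let $\Gamma$ be either $\lambda^{\mathbb Z}$ with $\lambda>1$, or $(0,\infty)$, in which case we put $\lambda=2$. Let $\mu\mapsto Q_\mu$ be a continuous homomorphism $\Gamma\to O(3)$. Set $g_\mu=\mu Q_\mu$ and $G=\{g_\mu:\mu\in\Gamma\}$. We call $v$ **$G$-self-similar** if
$$v(g_\mu x,\mu^2t)=\mu^{-1}Q_\mu v(x,t)\qquad(\mu\in\Gamma),$$
and likewise for initial data. For $Q_\mu=I$ these are the self-similar (SS) and $\lambda$-discretely self-similar (DSS) fields. Other choices give the rotated classes of [5].

### Previous results

For small data in $BMO^{-1}$, existence follows from Koch and Tataru [17]. For large data the known results are as follows.

- Jia and Šverák [15] treated SS data that are Hölder continuous away from the origin. Bradshaw and Tsai treated SS, DSS and rotated data in $L^{3,\infty}$ [4, 5].
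- The main theorems of Bradshaw and Tsai [6] give distributional SS and DSS solutions for data in $\dot B^{3/p-1}_{p,\infty}$, $3<p<6$. Albritton and Barker [1] extended existence to all $3<p<\infty$.
- Data in $L^2_{\rm loc}$ were treated by Lemarié-Rieusset [19] in the SS case and by Chae and Wolf [9] in the DSS case. See also [7, 14], and [18] for a recent account.

Large data in $BMO^{-1}$ are left open in [6]. The survey [8, §4.4] poses this problem for all four symmetry classes and expects that "a totally new approach is needed". To our knowledge it has remained open.

### Results

A **weak solution** on $[0,T)$ with data $v_0$ is a divergence-free $v\in L^2_{\rm loc}(\mathbb R^3\times[0,T))$ such that
$$\langle v_0,\varphi(0)\rangle+\iint v\cdot(\partial_t+\Delta)\varphi+(v\otimes v):\nabla\varphi\,dx\,dt=0\tag{1.2}$$
for all divergence-free $\varphi\in C_c^\infty(\mathbb R^3\times[0,T))$. For $p\in\{1,\infty\}$ we use the following condition.

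> $(\mathrm C_p)$ On every annulus $\{a<|x|<b\}$, $0<a<b<\infty$, one has $v_0=\operatorname{div}F+\nabla h$ with a symmetric matrix field $F\in L^p$ and a distribution $h$.

Condition $(\mathrm C_1)$ holds for data in $L^1_{\rm loc}(\mathbb R^3\setminus\{0\})$ or in $BMO^{-1}$, and so for all the data listed above. Condition $(\mathrm C_\infty)$ holds, for example, for data in $L^r_{\rm loc}(\mathbb R^3\setminus\{0\})$ with $r>3$. Both facts follow by applying the operator $\mathcal R$ of Section 3 to a cutoff of $v_0$.

**Theorem 1.** *Let $v_0\in\mathcal D'(\mathbb R^3;\mathbb R^3)$ be divergence free and $G$-self-similar, and let $\varepsilon>0$.*

**(a)** *There is a $G$-self-similar solution $v\in C^\infty(\mathbb R^3\times(0,\infty))$ of (NS), with smooth pressure, that satisfies (1.1) for $0<s<t$ and*
$$v(t)\to v_0\ \text{ in }\mathcal S'\text{ as }t\to0,\qquad 0<\sup_{x,t}\sqrt t\,|v|\le\varepsilon,\qquad \sqrt t\,|v|\to0\ \text{ as }\frac{|x|}{\sqrt t}\to\infty.$$

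*Under each hypothesis below, this solution can be chosen to have the further properties stated.*

**(b)** *If $(\mathrm C_1)$ holds, then $\int_0^T\!\int|v|^2(1+|x|)^{-4}dx\,dt<\infty$ for all $T<\infty$, and $v$ is a weak solution. It is also mild: (1.1) holds with $s=0$ and $v(0)=v_0$, with an absolutely convergent integral.*

**(c)** *If $v_0\in BMO^{-1}$, then the conclusions of (b) hold, $\sup_{t>0}\|v(t)\|_{BMO^{-1}}<\infty$, and $v(t)\to v_0$ weak-$*$ in $BMO^{-1}$.*

**(d)** *If $(\mathrm C_\infty)$ holds, then the conclusions of (c) hold and $v$ lies in the Koch–Tataru space:*
$$\sup_{x_0,R}\ R^{-3}\int_0^{R^2}\!\!\int_{B(x_0,R)}|v|^2\,dx\,dt<\infty.\tag{1.3}$$

**(e)** *If $v_0\in\dot B^{-1}_{\infty,\infty}$, then $\sup_{t>0}\|v(t)\|_{\dot B^{-1}_{\infty,\infty}}<\infty$.*

Letting $\varepsilon\to0$ gives infinitely many distinct solutions in each case. The hypothesis in (b) is optimal.

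**Corollary 2.** *For a divergence-free $G$-self-similar distribution $v_0$, the following are equivalent.*

1. *There is a weak solution with data $v_0$ on some interval $[0,T)$, with or without symmetry.*
2. *$v_0$ satisfies $(\mathrm C_1)$.*
3. *There are infinitely many global $G$-self-similar weak solutions with data $v_0$ that are mild and smooth for $t>0$.*

**What is new.** Part (a) removes every size and regularity hypothesis from the existence statements in [6] and [1]. It gives smooth solutions for every scaling factor $\lambda$, where the large-data DSS results above give weak ones. Part (c) answers the $BMO^{-1}$ question, and (e) is the endpoint $p=\infty$ of the Besov scale. For example, (c) applies to every multiple of
$$\big(\mathrm{p.v.}\tfrac1{x_2},\ \mathrm{p.v.}\tfrac1{x_3},\ \mathrm{p.v.}\tfrac1{x_1}\big),$$
which lies neither in $L^1_{\rm loc}$ nor in any $\dot B^{3/p-1}_{p,\infty}$ with $3<p<\infty$. Part (d) with $v_0=0$ gives nonzero self-similar solutions with zero data in the Koch–Tataru space. This is consistent with the uniqueness theorem in [17], because the quantity (1.3) is not small.

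**What is not claimed.** Our solutions receive energy from infinitely high frequencies at $t=0$. We do not claim that they satisfy a local energy inequality starting at $t=0$, or the energy-class remainder estimates of [6, 1]. We prove (1.3) only under $(\mathrm C_\infty)$, not for all data in $BMO^{-1}$.

### Method and credit

A high-frequency shear wave decays quickly, and its Reynolds stress can cancel a prescribed lower-frequency field. We write $v_0$ as an infinite sum of such self-cancelling pairs.

This interaction goes back to Bourgain and Pavlović [3]. Coiculescu and Palasek [13] and Cheskidov, Dai and Palasek [11] iterated it to prove non-uniqueness. Cheskidov and Hou [12] used it on the torus to construct global smooth solutions from prescribed distributional data. Spreading a wave over many frequencies to make $\sqrt t\,|v|$ small appears in [3] and in Chen, Liu and Yin [10]. The rank-one decomposition follows Nash [20].

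Those constructions do not give self-similar solutions. Here the cascade runs in the variable $|x|/\sqrt t$, along curved $G$-invariant phases. A wave profile built from a Riesz product (Lemma 4.2) keeps the residual stress bounded while contracting its local $L^1$ norms. This gives (b)–(e).

## 2. Notation and linear estimates

Let $\Omega=\mathbb R^3\setminus\{0\}$ and $A=\{\lambda^{-2}<|x|<\lambda^2\}$. Let $\mathcal B$ consist of $A$ and all balls contained in $A$. Fix a radial $0\le\zeta\in C_c^\infty(A)$ such that the functions $\zeta_j=\zeta(\lambda^{-j}\cdot)$, $j\in\mathbb Z$, sum to $1$ on $\Omega$. Normalize the Haar measure $d\mu$ on $\Gamma$ so that $\int_\Gamma\zeta(x/\mu)\,d\mu=1$ on $\Omega$.

Matrices carry the Frobenius norm. We write $F^\circ$ for the trace-free part of $F$, and $(\operatorname{div}F)_i=\partial_jF_{ij}$.

A tensor field has **weight $\alpha$** if $f(g_\mu x,\mu^2t)=\mu^{-\alpha}Q_\mu\cdot f(x,t)$, where $Q_\mu$ acts on tensors in the usual way. The same definition applies to fields independent of $t$. Scalars of weight $0$ are called **invariant**. A spatial derivative raises the weight by one. A smooth time-independent field of weight $\alpha$ on $\Omega$ is $O(|x|^{-\alpha})$. Supports of such fields are taken in $\Omega$.

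For $F\in L^1((1+|x|)^{-4}dx)$ define
$$\langle\mathbb P\operatorname{div}F,\varphi\rangle=-\int F:\nabla\mathbb P\varphi\,dx,\qquad\varphi\in\mathcal S.$$
This operator annihilates scalar multiples of $I$ and raises weights by one. If $F$ is bounded and $\operatorname{div}F\in L^4$, it agrees with the usual projection of $\operatorname{div}F$.

We use the following standard facts.

- One has $e^{t\Delta}\mathbb P\operatorname{div}F=K_t*F$, where $|\nabla^lK_t(x)|\le C_l(|x|+\sqrt t)^{-4-l}$ [17, 19].
- Riesz transforms are bounded on $BMO$, so $\mathbb P\operatorname{div}:BMO\to BMO^{-1}$ is bounded. Multiplication by a $C_c^\infty$ function preserves $BMO$, and is bounded on $BMO\cap L^1$ and on $B^s_{\infty,\infty}$.
- A bounded divergence-free solution of (1.1) on $[s,\infty)$ is smooth for $t>s$ and solves (NS) with a smooth pressure [16, §4].
- If $h\in L^\infty(\mathbb R)$ has spectrum in $\{\Lambda/2\le|\xi|\le2\Lambda\}$, then by [2, Lemmas 2.1 and 2.4]
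$$\|\partial_\theta e^{\tau\partial_\theta^2}h\|_\infty\le C\Lambda e^{-c\Lambda^2\tau}\|h\|_\infty.\tag{2.1}$$

Put $\omega(x,t)=t^{-3/4}(|x|+\sqrt t)^{-1/2}$. For continuous fields on $\mathbb R^3\times(0,\infty)$ define
$$\|u\|_*=\sup\sqrt t\,|u|,\qquad\|z\|_Z=\sup\frac{|z|}{\sqrt t\,\omega},\qquad\|F\|_Y=\sup\frac{|F|}{\omega}.$$
Then
$$\|z\|_*\le\|z\|_Z,\qquad\|u\otimes z\|_Y\le\|u\|_*\|z\|_Z,\qquad\int_0^{R^2}\!\!\int_{B(x_0,R)}\omega\le CR^3.\tag{2.2}$$

**Lemma 2.1.** *Let $\mathcal IF(t)=\int_0^tK_{t-s}*F(s)\,ds$. Then $\|\mathcal IF\|_Z\le C_1\|F\|_Y$. Moreover $\mathcal IF=\mathbb P\operatorname{div}\Xi$, where $|\Xi|\le C\|F\|_Y\min(1,t^{1/4}|x|^{-1/2})$.*

*Proof.* For $a>0$,
$$\int a(|x-y|+a)^{-4}|y|^{-1/2}dy\le C(|x|+a)^{-1/2}.$$
To see this, scale to $a=1$ and, for $|x|>2$, split the integral at $|y|=|x|/2$. Both $a|K_{a^2}|$ and the heat kernel at time $a^2$ are at most $Ca(|x|+a)^{-4}$. Hence, if $\|F\|_Y=1$,
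$$|\mathcal IF|\le C\int_0^ts^{-3/4}(t-s)^{-1/2}(|x|+\sqrt{t-s})^{-1/2}ds\le C\min(t^{-1/2},t^{-1/4}|x|^{-1/2}).$$
The field $\Xi=\int_0^te^{(t-s)\Delta}F(s)\,ds$ is estimated in the same way, without the factor $(t-s)^{-1/2}$. ∎

## 3. A scale-invariant potential for the data

Let $\mathcal T_a$ be the space of smooth $\varphi$ with $|\nabla^l\varphi|\le C_l(1+|x|)^{-a-l}$ for all $l$. Let $f\in\mathcal D'(\Omega)$ have weight $\alpha\in\{0,1,2\}$, and let $\varphi\in\mathcal T_{4-\alpha}$. With $\varphi_j=Q_{\lambda^j}^{-1}\cdot\varphi\circ g_{\lambda^j}$,
$$\langle f,\zeta_j\varphi\rangle=\lambda^{(3-\alpha)j}\langle f,\zeta\varphi_j\rangle=O(\lambda^{-|j|}),\tag{3.1}$$
because every $C^l(A)$ norm of $\varphi_j$ is $O(\min(1,\lambda^{-(4-\alpha)j}))$. We define $\langle f,\varphi\rangle=\sum_j\langle f,\zeta_j\varphi\rangle$.

For $f=v_0$ this extends the given pairing with $C_c^\infty(\mathbb R^3)$. Indeed, the same scaling gives $\langle v_0,(1-\sum_{i>j}\zeta_i)\varphi\rangle=O(\lambda^{2j})$ as $j\to-\infty$. In particular $v_0$ is tempered.

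If $\alpha\le1$ and $\varphi\in\mathcal T_{3-\alpha}$, then $\langle\operatorname{div}f,\varphi\rangle=-\langle f,\nabla\varphi\rangle$. To see this, insert the cutoff $\sum_{|j|\le n}\zeta_j$. By scaling, the term containing its gradient is $O(\lambda^{-n})$.

**Lemma 3.1.** *There is a symmetric trace-free $S\in\mathcal D'(\Omega)$ of weight $0$ with*
$$\langle v_0,\varphi\rangle=-\langle S,\nabla\mathbb P\varphi\rangle\qquad(\varphi\in\mathcal S),\tag{3.2}$$
*and there are smooth symmetric trace-free fields $S^n$ of weight $0$ with $S^n\to S$ in $\mathcal D'(\Omega)$. In the cases of Theorem 1 we can also arrange the following:*

- *in (b), (c) and (d), $S^n\to S$ in $L^1(A)$;*
- *in (c), $\zeta S^n$ is bounded in $BMO$;*
- *in (d), $S^n$ is bounded in $L^\infty$;*
- *in (e), $\zeta S^n$ is bounded in $B^0_{\infty,\infty}$.*

*Proof.* For a compactly supported vector distribution $f$, let $V=\Delta^{-1}f$ be its Newtonian potential and put
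$$\mathcal Rf=\nabla V+(\nabla V)^T-(\operatorname{div}V)I.$$
Then $\mathcal Rf$ is symmetric and $\operatorname{div}\mathcal Rf=f$. The kernel of $\mathcal R$ is homogeneous of degree $-2$. Locally, $\mathcal R$ gains one derivative in $W^{k,p}$, $1<p<\infty$, and in $B^s_{\infty,\infty}$.

*A local potential.* In cases (a), (c) and (e), put $S_0=\mathcal R(\zeta v_0)$. In (e) this is locally in $B^0_{\infty,\infty}$. In (c), write $v_0=\operatorname{div}F$ with $F\in BMO$. Then
$$S_0=\mathcal R\operatorname{div}(\zeta F)-\mathcal R(F\nabla\zeta)\in BMO,$$
since $\mathcal R\operatorname{div}$ is a combination of Riesz transforms, and $F\nabla\zeta\in L^4$ has compact support.

In cases (b) and (d), write $v_0=\operatorname{div}F+\nabla h$ on $A$ as in $(\mathrm C_p)$, and put
$$S_0=\zeta(F+hI)-\mathcal R\big((F+hI)\nabla\zeta\big).$$
We have $\Delta h=-\operatorname{div}\operatorname{div}F$. In (b), $F\in L^1\subset W^{-1,4/3}_{\rm loc}$, so $h\in W^{-1,4/3}_{\rm loc}$ by elliptic regularity, and $S_0^\circ\in L^1_{\rm loc}$. In (d), $h\in L^4_{\rm loc}$, so $S_0^\circ\in L^\infty$.

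In every case $\operatorname{div}S_0=\zeta v_0$, the field $S_0$ is smooth off $\operatorname{supp}\zeta$, and $\nabla^lS_0=O(|x|^{-2-l})$ at infinity.

*Normalization at the origin.* Let $a,b$ be orthonormal, and let $\psi\in C_c^\infty$ equal $\frac12(b\cdot x)^2$ near $0$. The symmetric field
$$\partial_b^2\psi\,a\otimes a-\partial_a\partial_b\psi\,(a\otimes b+b\otimes a)+\partial_a^2\psi\,b\otimes b$$
is divergence free and equals $a\otimes a$ at $0$. Subtracting a linear combination of such fields, we may assume $S_0(0)=0$.

*Averaging.* Write $F^{[\mu]}=Q_\mu\cdot F\circ g_\mu^{-1}$. On compact subsets of $\Omega$, the field $S_0^{[\mu]}$ and all its derivatives are $O(\mu^{-1})$ as $\mu\to\infty$ and $O(\mu^2)$ as $\mu\to0$. Hence $\tilde S=\int_\Gamma S_0^{[\mu]}d\mu$ converges and has weight $0$. Locally it is a smooth field plus an integral over a compact range of $\mu$. So $S=\tilde S^\circ$ has the local regularity of $S_0^\circ$. Also
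$$\operatorname{div}\tilde S=\int_\Gamma\zeta(x/\mu)\,v_0\,d\mu=v_0\quad\text{on }\Omega.$$
For $\varphi\in\mathcal S$ we have $\mathbb P\varphi=\varphi-\nabla\Delta^{-1}\operatorname{div}\varphi$ with $\Delta^{-1}\operatorname{div}\varphi\in\mathcal T_2$. Two integrations by parts give
$$-\langle S,\nabla\mathbb P\varphi\rangle=-\langle\tilde S,\nabla\mathbb P\varphi\rangle=\langle v_0,\mathbb P\varphi\rangle=\langle v_0,\varphi\rangle.$$

*Smoothing.* Let $\rho_a$ be a radial, compactly supported mollifier at scale $a$. For large $n$ put
$$S^n=\int_\Gamma\big(\rho_{1/n}*(\zeta S)\big)^{[\mu]}d\mu.$$
Locally only a compact range of $\mu$ contributes, and $\int_\Gamma(\zeta S)^{[\mu]}d\mu=S$. The remaining claims follow from the usual properties of mollification. ∎

## 4. Invariant phases and wave profiles

A **frame** $(O,\phi,e)$ consists of a $G$-invariant open set $O\subset\Omega$, a smooth invariant function $\phi:O\to\mathbb R$ with $\nabla\phi\neq0$, and a smooth unit vector field $e$ on $O$ of weight $0$ with $e\cdot\nabla\phi=0$.

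**Lemma 4.1.** *There are frames $(O_j,\phi_j,e_j)$, $1\le j\le J$, and a constant $C_0$, depending only on $G$, with the following property. For every smooth symmetric trace-free $T$ of weight $0$ and every $\eta>0$,*
$$T=\sum_{j=1}^Jr_j\,(e_j\otimes e_j)^\circ,\qquad\sum_{j=1}^Jr_j\le C_0(|T|+\eta),$$
*where each $r_j\ge0$ is smooth, invariant, supported in $O_j$, and not identically zero.*

*Proof.* We first show that for each $x_0\in\Omega$ and each unit vector $a$ there is a frame with $x_0\in O$ and $e(x_0)=a$.

If $\Gamma$ is discrete, take a ball around $x_0$ whose images under $G$ are disjoint. On it put $e=a$ and $\phi=\xi\cdot x$, with $0\ne\xi\perp a$. Extend by symmetry.

If $\Gamma=(0,\infty)$, the map $\Pi(x)=Q_{|x|}^{-1}x/|x|$ is a submersion $\Omega\to\mathbb S^2$ with $\Pi\circ g_\mu=\Pi$. Choose a nonzero tangent vector $\xi$ at $\Pi(x_0)$ orthogonal to $d\Pi_{x_0}a$, and put $\phi=\xi\cdot\Pi$. Then $\nabla\phi(x_0)$ is nonzero and orthogonal to $a$. Let $e$ be the normalized projection of $Q_{|x|/|x_0|}a$ onto $(\nabla\phi)^\perp$, and let $O$ be the set where $\nabla\phi$ and this projection are nonzero.

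Now let $a_1,\dots,a_6$ be the vectors $(1,\pm1,0)/\sqrt2$, $(1,0,\pm1)/\sqrt2$, $(0,1,\pm1)/\sqrt2$. The matrices $a_i\otimes a_i$ form a basis of the symmetric matrices, and $I=\frac12\sum a_i\otimes a_i$. Take six frames with $e_i(x_0)=a_i$. On an invariant neighbourhood of $x_0$, the $e_i\otimes e_i$ form a basis whose dual functionals $\ell_i$ are smooth and bounded and satisfy $\ell_i(I)\ge\frac14$.

Finitely many such neighbourhoods cover $\overline A$, and hence $\Omega$. Take a subordinate invariant partition of unity with nonzero members, obtained by averaging bump functions over $G$ and normalizing. For each member $\psi$ use the six coefficients
$$\psi\,\ell_i\big(T+C\sqrt{|T|^2+\eta^2}\,I\big).$$
For a large fixed $C$ they are positive wherever $\psi>0$. Summing and taking trace-free parts proves the lemma. ∎

A bar denotes the mean over $\theta\in\mathbb R/2\pi\mathbb Z$.

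**Lemma 4.2.** *Let $H,\eta>0$, and let $r$ be smooth and invariant with $0\le r\le H^2$. There are real trigonometric polynomials $f(x,\theta)$ and $q(x,\theta)$ in $\theta$, whose coefficients are smooth invariant functions vanishing where $r=0$, such that*
$$0\le f\le1,\qquad\overline f=r/H^2,\qquad|q|\le4Hf,\qquad\overline q=0,\qquad r-\eta\le\tfrac12\overline{q^2}\le r,\tag{4.1}$$
$$\sqrt\tau\,\big|\partial_\theta e^{\tau\partial_\theta^2}q\big|\le\eta\qquad(\tau>0).\tag{4.2}$$
*Moreover $q(x,\cdot)\not\equiv0$ where $r(x)>0$.*

*Proof.* For $\beta\in[0,1]$, the $D$-th Fejér mean of the indicator of $\{|\theta|<\pi\beta\}$ is
$$f_D(\beta,\theta)=\beta+\sum_{l=1}^D\Big(1-\frac l{D+1}\Big)\frac{2\sin(l\pi\beta)}{l\pi}\cos l\theta.$$
It is smooth in $\beta$, takes values in $[0,1]$, and has mean $\beta$. Thus $\overline{f_D^2}\le\beta$. By Parseval's identity, $\overline{f_D^2}\to\beta$ uniformly in $\beta$ as $D\to\infty$. Put $f=f_D(r/H^2,\theta)$, with $D$ so large that $H^2\overline{f^2}\ge r-\eta$.

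Next consider the classical complex Riesz products (see [21, Ch. V])
$$P_k=\prod_{l=1}^k\big(1+in^{-1/2}\cos4^l\theta\big),\qquad0\le k\le n.$$
They satisfy $|P_k|\le(1+1/n)^{n/2}<2$, and $P_{k-1}$ has degree less than $4^k/3$. Hence $P_k-P_{k-1}$ has its frequencies in $\frac234^k<|\xi|<\frac434^k$, and $\overline{P_k}=1$.

The functions
$$p_k=\operatorname{Im}(P_k-P_{k-1})=n^{-1/2}(\operatorname{Re}P_{k-1})\cos4^k\theta$$
are therefore orthogonal, and $\overline{p_k^2}=\frac1{2n}\overline{(\operatorname{Re}P_{k-1})^2}\ge\frac1{2n}$. So for some $c_n\in(0,2]$ the function $p=c_n\operatorname{Im}P_n=c_n\sum_kp_k$ satisfies
$$\overline{p^2}=2,\qquad|p|\le4,\qquad|c_np_k|\le4n^{-1/2}.$$

Put $L=2D+1$ and $q=Hf(x,\theta)\,p(L\theta)$. Since $f^2$ has degree less than $L$, we get $\frac12\overline{q^2}=H^2\overline{f^2}$. The function $f\,p_k(L\theta)$ has its frequencies in $\frac124^kL\le|\xi|\le2\cdot4^kL$. This proves (4.1) and the last assertion. By (2.1),
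$$\sqrt\tau\,|\partial_\theta e^{\tau\partial_\theta^2}q|\le CHn^{-1/2}\sum_k\sqrt\tau\,4^kL\,e^{-c\tau(4^kL)^2}\le CHn^{-1/2}.$$
Taking $n$ large gives (4.2). ∎

## 5. One wave

Fix a frame $(O,\phi,e)$. Put $\kappa=|\nabla\phi|$ and $\nu=\nabla\phi/\kappa$. Let $N\ge2$ and $d=|x|+N\sqrt t$. In this section constants do not depend on $N$. Since $d^2\ge N\sqrt t\,(|x|+\sqrt t)$,
$$Nd^{-2}\le t^{-1/2}d^{-1}\le N^{-1/2}\omega.\tag{5.1}$$

### Calculus of oscillating fields

Let $\mathcal P_\alpha$ be the set of finite sums of terms $c(x)\tau^ae^{-b\tau}e^{il\theta}$. Here $a\ge0$, $b\ge1$ and $l$ are integers, and $c$ is a smooth tensor field of weight $\alpha$ supported in $O$. For $h\in\mathcal P_\alpha$ put
$$[h](x,t)=h\big(x,N\phi(x),N^2\kappa(x)^2t\big).$$
This field has weight $\alpha$. On the support of the coefficients, $\kappa$ is comparable to $|x|^{-1}$. Hence, for $\alpha\ge0$,
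$$|[h]|\le C|x|^{-\alpha}e^{-cN^2t/|x|^2}\le Cd^{-\alpha}.\tag{5.2}$$
The chain rule gives $\partial_t[h]=N^2[\kappa^2h_\tau]$ and
$$\nabla[h]=N[\kappa h_\theta\otimes\nu]+[\nabla_xh+2\tau h_\tau\otimes\nabla\log\kappa].\tag{5.3}$$
Both profiles on the right belong to $\mathcal P_{\alpha+1}$. In particular $[h]$, extended by zero at $x=0$, is smooth on $\mathbb R^3\times(0,\infty)$. Applying (5.3) twice, we get for $h\in\mathcal P_0$
$$(\partial_t-\Delta)[h]=N^2[\kappa^2(h_\tau-h_{\theta\theta})]+O(Nd^{-2}).\tag{5.4}$$

If $h\in\mathcal P_\alpha$ and $\overline h=0$, put $h^\flat=\kappa^{-1}\partial_\theta^{-1}h\otimes\nu\in\mathcal P_{\alpha-1}$. By (5.3),
$$N[h]=\operatorname{div}[h^\flat]+[h^\sharp]\qquad\text{for some }h^\sharp\in\mathcal P_\alpha.\tag{5.5}$$
The divergence theorem then gives, for every $h\in\mathcal P_0$,
$$\Big|\int_B[h-\overline h]\,dx\Big|\le\frac CN\qquad(B\in\mathcal B,\ t\ge0).\tag{5.6}$$
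At $t=0$ this also applies to profiles independent of $\tau$, after multiplying them by $e^{-\tau}$.

We also need two pointwise estimates at fixed $t>0$:
$$|u|\le d^{-1},\ |\nabla u|\le Nd^{-2}\ \Longrightarrow\ |\mathbb Pu|\le Cd^{-1}\log N;\qquad|u|\le d^{-2}\ \Longrightarrow\ |\nabla\Delta^{-1}u|\le Cd^{-1}.\tag{5.7}$$

For the first, $\mathbb P$ is a multiple of the identity plus a principal value convolution. Its kernel is $O(|x-y|^{-3})$ and has mean zero on spheres. Write $d=d(x)$, and note that $d(y)\ge d/2$ when $|x-y|\le d/2$.

- The region $|x-y|<d/(2N)$ contributes $O(d^{-1})$, by the gradient bound.
- The region $d/(2N)\le|x-y|\le d/2$ contributes $O(d^{-1}\log N)$.
- The rest contributes at most $C\int_{|x-y|>d/2}|x-y|^{-3}|y|^{-1}dy\le Cd^{-1}$, since $|x|\le d$.

For the second, the kernel is $O(|x-y|^{-2})$. The region $|x-y|\le d/2$ contributes $O(d^{-1})$, and the rest contributes at most $C\int_{|x-y|>d/2}|x-y|^{-2}|y|^{-2}dy\le Cd^{-1}$.

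### The wave

Let $q(x,\theta)$ be a real trigonometric polynomial with $\overline q=0$ and smooth invariant coefficients supported in $O$. We also write $q$ for $e^{\tau\partial_\theta^2}q\in\mathcal P_0$. Define
$$\Theta=\big[q\,(e\otimes\nu+\nu\otimes e)+\tfrac12\overline{q^2}\,(e\otimes e)^\circ\big],\qquad w=N[\kappa q_\theta e],\qquad U=\mathbb P\operatorname{div}\Theta.\tag{5.8}$$
The field $\Theta$ is symmetric, trace free and of weight $0$. The fields $w$ and $U$ have weight $1$. By the definition of $w$ and (5.2),
$$\sqrt t\,|w|\le\sup\sqrt\tau\,|q_\theta|,\qquad|w|\le\frac{CN}{|x|},\qquad|w|\le\frac{C|x|}{\sqrt t\,d}.\tag{5.9}$$

**Lemma 5.1.** *There is a matrix field $E$ of weight $2$ such that, for $0<s<t$,*
$$U(t)=e^{(t-s)\Delta}U(s)+\int_s^tK_{t-\sigma}*(E-w\otimes w)(\sigma)\,d\sigma,\tag{5.10}$$
*and*
$$\mathcal E:=\|U-w\|_Z+\|E\|_Y+\big\|2|w|^2-(\Delta-\partial_t)[q^2]\big\|_Y\le CN^{-1/2}\log N.\tag{5.11}$$
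*If $q\not\equiv0$, then $\||w|^2\|_Y\to\infty$ as $N\to\infty$.*

*Proof.* Let $\tilde\Theta$ be defined as $\Theta$, but with $e\otimes e$ in place of $(e\otimes e)^\circ$. Then $U=\mathbb P\operatorname{div}\tilde\Theta$. By (5.3) and $e\cdot\nu=0$,
$$\operatorname{div}\tilde\Theta=w+[h_1],\qquad\operatorname{div}[q\,(e\otimes\nu-\nu\otimes e)]=w+[h_2],\qquad h_1,h_2\in\mathcal P_1.$$
Both fields lie in $L^4$ for $t>0$. The second is divergence free, being the divergence of an antisymmetric matrix. Hence
$$U-w=[h_2]+\mathbb P[h_1-h_2].$$
By (5.2), (5.3) and (5.7), this is $O(d^{-1}\log N)$.

We have $q_\tau=q_{\theta\theta}$ and $\partial_\tau\frac12\overline{q^2}=-\overline{q_\theta^2}$. So (5.4) gives
$$(\partial_t-\Delta)\tilde\Theta+w\otimes w=N^2\big[\kappa^2(q_\theta^2-\overline{q_\theta^2})\,e\otimes e\big]+E_1,\qquad|E_1|\le CNd^{-2}.$$
Because $(e\otimes e)\nu=0$, the divergence of the first term on the right is $N^2[h_3]$, with $h_3\in\mathcal P_3$ and $\overline{h_3}=0$. Put
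$$E=E_1+N[h_3^\flat]+N\nabla\Delta^{-1}[h_3^\sharp].$$
By (5.5), $\operatorname{div}(\partial_t-\Delta)\tilde\Theta=\operatorname{div}(E-w\otimes w)$. Since $N|[h_3^\sharp]|\le CNd^{-3}\le Ct^{-1/2}d^{-2}$, estimate (5.7) gives $|E|\le Ct^{-1/2}d^{-1}$.

On $\mathbb R^3\times[s,t]$ the field $\tilde\Theta$ is bounded together with its derivatives. Applying $\mathbb P\operatorname{div}$ to its Duhamel formula gives (5.10).

Next, $(\partial_\theta^2-\partial_\tau)q^2=2q_\theta^2$. So (5.4) gives $(\Delta-\partial_t)[q^2]=2|w|^2+O(Nd^{-2})$. Now (5.11) follows from (5.1).

For the last claim, choose $(x_*,\theta_*,\tau_*)$ with $\tau_*>0$ at which $q_\theta\ne0$. Since $\nabla\phi(x_*)\ne0$, there are points $x_N\to x_*$ with $N\phi(x_N)\in\theta_*+2\pi\mathbb Z$. At $x_N$ and $t=\tau_*(N\kappa(x_N))^{-2}$ we have $|w|^2\ge cN^2$ and $\omega\le CN^{3/2}$. ∎

## 6. The iteration

### Parameters

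With $C_1$ from Lemma 2.1, fix $\delta>0$ so small that $\varrho=2(1+C_1)\delta$ satisfies
$$\delta+\varrho\le\min\Big(\varepsilon,\ 1,\ \frac1{4C_1}\Big).\tag{6.1}$$
Stage $m\ge1$ will add $J$ waves, indexed by $I_m=\{(m-1)J+1,\dots,mJ\}$, and then fix a time $t_m\in(0,t_{m-1}/2]$. We start with $t_0=1$ and put
$$\eta_m=2^{-m}t_{m-1}^{3/2}.$$

We use targets $S^{(m)}$, with $S^{(0)}=0$ and increments $V_m=S^{(m)}-S^{(m-1)}$. They are chosen from Lemma 3.1 as follows.

*In all cases except (d).* In cases (b) and (c), first pass to a subsequence with $\sum\|S^{n+1}-S^n\|_{L^1(A)}<\infty$. Join $0,S^1,S^2,\dots$ by line segments. Divide the $n$-th segment into finitely many equal steps of sup norm at most $1/n$. Let $S^{(m)}$ be the successive division points, and put $M_0=1$.

*In case (d).* At the start of stage $m$, let $S^{(m)}$ be one of the $S^n$ with $\|S^{(m)}-S\|_{L^1(A)}\le\eta_m$. Put $M_0=2\sup_n\|S^n\|_\infty$. Then $\|V_{m+1}\|_{L^1(A)}\le2\eta_m$.

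In every case
$$S^{(m)}\to S\text{ in }\mathcal D'(A),\qquad\|V_m\|_\infty\le M_0,\qquad\|V_m\|_{L^1(A)}\to0.\tag{6.2}$$
In cases (b), (c) and (d) we also have $\sum\|V_m\|_{L^1(A)}<\infty$. The uniform bounds in Lemma 3.1 pass to $S^{(m)}$ by convexity.

Finally, fix $H\ge12C_0$ so large that
$$M:=M_0+J+6HJ\quad\text{satisfies}\quad C_0(M+1)\le H^2.$$

### Stage $m$

Define the residual
$$T_m=S^{(m)}-\sum_{k\le(m-1)J}\Theta_k(\cdot,0).$$
It is smooth, symmetric, trace free and of weight $0$. Assume inductively that $\|T_m\|_\infty\le M$. This holds for $m=1$.

Lemma 4.1 with $\eta=\eta_m$ gives, after relabelling the frames,
$$T_m=\sum_{k\in I_m}r_k(e_k\otimes e_k)^\circ,\qquad\sum_{k\in I_m}r_k\le C_0(|T_m|+\eta_m)\le H^2.\tag{6.3}$$
For $k\in I_m$, let $f_k,q_k$ be given by Lemma 4.2 for $r_k$, with tolerance $\min(\eta_m,2^{-k}\delta)$. Let $\Theta_k,w_k,U_k,E_k,\mathcal E_k$ be the objects of Section 5 at a frequency $N_k$. For any $N_k$, (4.2) and (5.9) give
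$$\|w_k\|_*\le2^{-k}\delta.\tag{6.4}$$

Choose the $N_k$ one after another, so large that
$$\mathcal E_k+2\sum_{i<k}\big\||w_i||w_k|\big\|_Y\le2^{-k}\delta,\tag{6.5}$$
$$|\Theta_k|\le2^{-k}\quad\text{on }A\times[t_{m-1},\infty),\tag{6.6}$$
and, for all $B\in\mathcal B$ and $t\ge0$,
$$\int_Bf_k(x,N_k\phi_k)\,dx\le H^{-2}\!\int_Br_k+\eta_m,\qquad\int_B[q_k^2](x,t)\,dx\le2\int_Br_k+\eta_m,\tag{6.7}$$
$$\int_B\int_0^\infty|w_k|^2\,dt\,dx\le\int_Br_k+\eta_m.\tag{6.8}$$
For $k=1$ we also require $\||w_1|^2\|_Y>1$, which Lemma 5.1 allows.

Each condition holds for all large $N_k$:

- For (6.5), use (5.11). By (5.9) and (5.1), $|w_i||w_k|\le CN_iN_k^{-1/2}\omega$, with $C$ independent of $N_k$.
- Condition (6.6) follows from (5.2).
- Condition (6.7) follows from (5.6) and (4.1), since $\overline{q_k^2}$ decreases in $\tau$.
- For (6.8), note that $\int_0^\infty|w_k|^2dt=W(x,N_k\phi_k)$, where $W=\int_0^\infty(\partial_\theta q_k)^2d\tau$. Its mean is $\frac12\overline{q_k^2}|_{\tau=0}\le r_k$, so (5.6) applies.

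End the stage by choosing $t_m\le t_{m-1}/2$ so small that
$$|\Theta_k(x,t)-\Theta_k(x,0)|+t_m|w_k(x,t)|^2\le2^{-k}\qquad(k\in I_m,\ x\in A,\ 0\le t\le t_m).\tag{6.9}$$

### Closing the induction

We have $T_{m+1}=V_{m+1}+T_m-\sum_{k\in I_m}\Theta_k(\cdot,0)$. By (6.3), (5.8) and (4.1), and since $4\sqrt2<6$,
$$|T_{m+1}|\le|V_{m+1}|+J\eta_m+6H\sum_{k\in I_m}f_k(x,N_k\phi_k).$$
Thus $\|T_{m+1}\|_\infty\le M$, and the construction continues.

From now on, constants are independent of $k$ and $m$. Integrate the last inequality, and use (6.7), (6.3) and $6C_0/H\le\frac12$. This gives
$$\int_B|T_{m+1}|\le\frac12\int_B|T_m|+\int_B|V_{m+1}|+C\eta_m\qquad(B\in\mathcal B).\tag{6.10}$$
Consequently $\|T_m\|_{L^1(A)}\to0$ in all cases, and $\sum_m\|T_m\|_{L^1(A)}<\infty$ in cases (b), (c) and (d).

For $t<1$ define $m(t)$ by $t_{m(t)}\le t<t_{m(t)-1}$. For $t\ge1$ put $m(t)=0$.

**Lemma 6.1.** *We have $\sum_k|\Theta_k(x,t)|\le C\log(2+|x|^2/t)$. The sum $\Theta=\sum_k\Theta_k$ satisfies*
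$$\sup_{t>0}\|\Theta(t)-S^{(m(t))}\|_{L^\infty(A)}<\infty,\qquad\lim_{t\to0}\|\Theta(t)-S^{(m(t))}\|_{L^1(A)}=0.$$

*Proof.* By the maximum principle, $|q_k|\le4H$ for all $\tau$. So
$$|\Theta_k|\le\sqrt2\,|[q_k]|+r_k\le6H+H^2.$$
Let $x\in A$ and $m=m(t)$. By (6.6), $|\Theta_k|\le2^{-k}$ for $k>mJ$. Since $t_m\le2^{-m}$, we have $m\le C\log(2+1/t)$. This proves the first bound on $A$, and scaling gives it everywhere.

For $t\ge1$ we have $|\Theta|\le1$ on $A$. For $t<1$ write
$$\Theta(t)-S^{(m)}=-T_m+\sum_{k\in I_m}\Theta_k(t)+\sum_{k\le(m-1)J}\big(\Theta_k(t)-\Theta_k(0)\big)+\sum_{k>mJ}\Theta_k(t).$$
The first two terms are uniformly bounded. They tend to $0$ in $L^1(A)$, by $\|T_m\|_{L^1(A)}\to0$, (6.3) and the second inequality in (6.7).

In the last two sums, the $k$-th term is at most $2^{-k}$ on $A$, by (6.9) and (6.6). For fixed $k$, $\Theta_k(t)\to\Theta_k(0)$ uniformly on $A$. So both sums are bounded and tend to $0$ uniformly on $A$. ∎

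## 7. Proof of Theorem 1

### The exact solution

Put
$$w=\sum_kw_k,\qquad y=\sum_k(U_k-w_k),\qquad F_0=\sum_kE_k+\sum_{i\ne k}w_i\otimes w_k.$$
By (6.4) and (6.5), each of $\|w\|_*$, $\|y\|_Z$ and $\|F_0\|_Y$ is at most $\delta$. Consider the map
$$z\mapsto y-\mathcal IF(z),\qquad F(z)=F_0+w\otimes z+z\otimes w+z\otimes z,$$
on the set of continuous fields of weight $1$ with $\|z\|_Z\le\varrho$. It preserves the weight. By Lemma 2.1, (2.2) and (6.1), its values have norm at most $\varrho/2+C_1(2\delta+\varrho)\varrho\le\varrho$. Its Lipschitz constant is at most $2C_1(\delta+\varrho)\le\frac12$.

Let $z$ be the fixed point, let $F=F(z)$, and put
$$v=w+z=\sum_kU_k-\mathcal IF.$$
Then $v$ is divergence free and $G$-self-similar, and $\|v\|_*\le\delta+\varrho\le\varepsilon$. Also
$$F=v\otimes v+\sum_k(E_k-w_k\otimes w_k).$$
All these series converge uniformly for times at least $s>0$. Sum (5.10) over $k$ and subtract the identity
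$$\mathcal IF(t)=e^{(t-s)\Delta}\mathcal IF(s)+\int_s^tK_{t-\sigma}*F(\sigma)\,d\sigma.$$
The result is (1.1) for $0<s<t$. Since $v$ is bounded on $\mathbb R^3\times[s,\infty)$ for each $s>0$, it is a smooth solution of (NS).

### Part (a)

By (6.5) and (2.2),
$$\Big||w|^2-\sum_k|w_k|^2\Big|\le\delta\omega,\qquad|z|^2\le\varrho^2\omega.\tag{7.1}$$
If $v\equiv0$, then $w=-z$, so $|w_1|^2\le(\delta+\varrho^2)\omega\le\omega$. This contradicts the choice of $N_1$. Hence $\|v\|_*>0$.

Each $\sqrt t\,|w_k|$ tends to $0$ as $|x|/\sqrt t\to\infty$, by (5.9), and so does $\sqrt t\,|z|$. By (6.4), the same holds for $\sqrt t\,|v|$.

It remains to identify the initial value. By Lemmas 6.1 and 2.1,
$$v(t)=\mathbb P\operatorname{div}\big(\Theta(t)-\Xi(t)\big),\tag{7.2}$$
where $\Xi$ is bounded and $\Xi(t)\to0$ pointwise on $\Omega$. Thus $\mathbb P\operatorname{div}\Xi(t)\to0$ in $\mathcal S'$.

Let $\varphi\in\mathcal S$ and $\Phi=\nabla\mathbb P\varphi\in\mathcal T_4$. As in (3.1),
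$$\langle\Theta(t),\Phi\rangle=\sum_j\lambda^{3j}\big\langle\Theta(\lambda^{-2j}t),\zeta\Phi_j\big\rangle.\tag{7.3}$$
By Lemma 6.1 and (6.2), the family $\{\Theta(t)\}_{t>0}$ is bounded in $\mathcal D'(A)$ and tends to $S$ there as $t\to0$. By the uniform boundedness principle, the $j$-th term of (7.3) is $O(\lambda^{-|j|})$ uniformly in $t$. Dominated convergence gives $\langle\Theta(t),\Phi\rangle\to\langle S,\Phi\rangle$. By (3.2), $v(t)\to v_0$ in $\mathcal S'$.

### Part (b)

The function $\mathcal W=\sum_k\int_0^\infty|w_k|^2dt$ is invariant. By (6.8) and (6.3),
$$\int_A\mathcal W\le C\sum_m\big(\|T_m\|_{L^1(A)}+\eta_m\big)<\infty.$$
Summing over annuli, and using (7.1), we obtain
$$\int_{B(0,R)}\mathcal W\le CR^3\quad(R>0),\qquad|v|^2\le2\sum_k|w_k|^2+2\omega.\tag{7.4}$$
This gives the weighted $L^2$ bound.

Now let $s\to0$ in (1.1). The linear term tends to $e^{t\Delta}v_0$, because $v(s)\to v_0$ in $\mathcal S'$. The integral over $(0,t/2)$ converges absolutely by the weighted bound and the decay of $K$. The integral over $(t/2,t)$ does so because $v$ is bounded there. So $v$ is mild. Similarly, testing (NS) on $[s,\infty)$ and letting $s\to0$ gives (1.2).

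This argument also applies in cases (c) and (d).

### Part (c)

In cases (c) and (d), Lemmas 3.1 and 6.1 show that $\zeta\Theta(t)$ is bounded in $BMO$ and $\Theta(t)$ is bounded in $L^1(A)$, uniformly in $t>0$. By scaling,
$$\sup_{j,t}\|\zeta_j\Theta(t)\|_{BMO}<\infty,\qquad\sup_t\int_{B(0,R)}|\Theta(t)|\le CR^3.$$
A ball $B(x_0,R)$ with $R\le|x_0|/2$ meets the supports of a bounded number of the $\zeta_j$. Any other ball $B(x_0,R)$ lies in $B(0,3R)$. In both situations the mean oscillation of $\Theta(t)$ on the ball is uniformly bounded.

Hence $\sup_t\|\Theta(t)\|_{BMO}<\infty$, and (7.2) gives the bound in $BMO^{-1}$. Together with convergence in $\mathcal S'$, this gives weak-$*$ convergence.

### Part (d)

By (7.4) and (2.2), it suffices to show that
$$\sum_k\int_0^{R^2}\!\!\int_B|w_k|^2\le CR^3,\qquad B=B(x_0,R).$$
Fix a small $c=c(\lambda)>0$. If $R\ge c|x_0|$, the bound follows from (7.4). Otherwise we may rescale so that $B\subset A$ and $R<1$. Let $m=m(R^2)$.

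*Earlier stages.* If $k\in I_l$ with $l<m$, then $R^2<t_l$. By (6.9), wave $k$ contributes at most $2^{-k}|B|$.

*Stage $m$.* By (6.5),
$$2|w_k|^2\le(\Delta-\partial_t)[q_k^2]+\omega,\qquad0\le[q_k^2]\le16H^2.$$
Multiply by a spatial cutoff $0\le\chi\le1$ that equals $1$ on $B$, is supported in $B(x_0,2R)$, and has $|\Delta\chi|\le CR^{-2}$. Integrate by parts over $\mathbb R^3\times(s,R^2)$ and let $s\to0$. Each of these $J$ waves contributes at most $CR^3$.

*Later stages.* For $l>m$ we have $\eta_l\le2^{-l}t_m^{3/2}\le2^{-l}R^3$, and $\int_B|V_{l+1}|\le2\eta_l$. Summing (6.10) gives
$$\sum_{l>m}\int_B|T_l|\le2\int_B|T_{m+1}|+C\sum_{l>m}\eta_l\le CR^3.$$
By (6.8) and (6.3), these stages together contribute at most $CR^3$. This proves (1.3).

### Part (e)

We use the norm $\sup_{a>0}\sqrt a\,\|e^{a\Delta}\cdot\|_\infty$ on $\dot B^{-1}_{\infty,\infty}$. Since $\Xi$ is bounded, (7.2) reduces the claim to
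$$\sqrt a\,|K_a*\Theta(t)(x)|\le C\qquad\text{for all }a,t,x.$$
By scaling we may assume $1\le|x|+\sqrt a\le\lambda$. Split $\Theta=\sum_j\zeta_j\Theta$, and fix a large $j_0=j_0(\lambda)$.

For $|j|>j_0$, the function $K_a(x-\cdot)$ satisfies the $\mathcal T_4$ bounds on $\operatorname{supp}\zeta_j$, uniformly in $a$ and $x$. These terms are $O(\lambda^{-|j|})$, as in (7.3).

For $|j|\le j_0$, the fields $\zeta_j\Theta(t)$ are uniformly bounded in $B^0_{\infty,\infty}$, by Lemmas 3.1 and 6.1. Since $\mathbb P\operatorname{div}$ maps this space boundedly into $\dot B^{-1}_{\infty,\infty}$, these terms are $O(a^{-1/2})$. This completes the proof of Theorem 1. ∎

## 8. Proof of Corollary 2

Theorem 1(b) gives $2\Rightarrow3$, and $3\Rightarrow1$ is immediate.

Assume statement 1. Fix a ball $B$ and $\chi\in C_c^\infty([0,T))$ with $\chi(0)=1$. For a divergence-free $\psi\in C_c^\infty(B)$ put
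$$\varphi(t)=\chi(t)\,\rho_{\sqrt t}*\psi,$$
with the radial mollifier of Section 3. Then $\hat\varphi=\chi(t)\,b(t|\xi|^2)\hat\psi$, where $b$ is smooth on $[0,\infty)$, decays rapidly with all its derivatives, and has $b(0)=1$. So $\varphi$ is an admissible test function in (1.2), with $\varphi(0)=\psi$. Its support lies in a compact set independent of $\psi$.

Plancherel's identity, Poincaré's inequality and $\operatorname{div}\psi=0$ give
$$\|(\partial_t+\Delta)\varphi\|_{L^2_{x,t}}\le C\|\psi\|_{H^1}\le C\|\nabla\psi+(\nabla\psi)^T\|_{L^2}.$$
By the Riesz representation theorem, $\iint v\cdot(\partial_t+\Delta)\varphi=\int F_1:\nabla\psi$ for a symmetric $F_1\in L^2(B)$ independent of $\psi$. The quadratic term in (1.2) equals $\int F_2:\nabla\psi$, where
$$F_2=\int_0^T\chi(t)\,\rho_{\sqrt t}*(v\otimes v)(t)\,dt$$
is symmetric and belongs to $L^1(B)$.

Thus $v_0-\operatorname{div}(F_1+F_2)$ annihilates all divergence-free test fields on $B$. By de Rham's theorem it is a gradient. Since $B$ is arbitrary, $(\mathrm C_1)$ holds. ∎
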